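\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Fleming--Viot particle systems in a cone:\\ particle configurations, flux and genealogy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ Brownian particles in a convex cone of $\R^d$ with a constant drift that confines them near the vertex. A particle that hits the boundary jumps onto another particle. For large $N$ we show that this system has a unique equilibrium, and we describe it as $N\to\infty$. The empirical measure converges to the minimal quasi-stationary distribution. Further out, the particles follow the Dirichlet ground state of the cone truncated at height $L=\log N+(d+p+1)\log\log N+\mathrm{const}$, where $p$ is the harmonic exponent of the cone. If $\Lambda$ is the principal eigenvalue of the cone truncated at height one, then on the time scale $L^3/2\Lambda$ the flux of absorbed particles is $\frac12+\Lambda/L^2$ per particle, its fluctuations converge to an explicit L\'evy process, and the genealogy converges to the Bolthausen--Sznitman coalescent.
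\end{abstract}

\section{Introduction}

Let $K\subset\R^d$ be a nonempty open convex cone with vertex at the origin, such that the first coordinate $x_1$ is positive at every nonzero point of $\overline K$. We consider $N$ particles that move in $K$ as independent Brownian motions with drift $-e_1=(-1,0,\dots,0)$. When a particle hits $\partial K$, it jumps to the position of one of the other $N-1$ particles, chosen uniformly. This is the Fleming--Viot particle system of Burdzy, Ho{\l}yst and March \cite{bhm}. If each jump is read as one death and one birth, it is a branching Brownian motion with absorption whose branching rate keeps the population constant.

On the half-line, Berestycki, Berestycki and Schweinsberg \cite{bbs15} proved that the particles of critical branching Brownian motion with absorption arrange themselves along an exponential multiplied by a sine. They asked whether the same holds for the Fleming--Viot system in equilibrium, on an interval whose length is proportional to $\log N+3\log\log N$. Tough \cite{tough} later proved that the equilibrium on the half-line converges to the minimal quasi-stationary distribution. Such a statement is called a selection principle; see also \cite{afgj}. Brunet and Derrida \cite{bd26} have predicted the leading correction to the flux of absorbed particles.

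These questions belong to the theory of Brunet, Derrida, Mueller and Munier \cite{bdmm1,bdmm2} for populations of size $N$ under selection. That theory predicts a correction to the speed governed by the length $\log N+3\log\log N$, L\'evy fluctuations on the time scale $\log^3N$, and a Bolthausen--Sznitman genealogy. The leading correction was proved for two models in \cite{bg,mmq}. The genealogy was obtained in \cite{bbs13} for a population whose size fluctuates, and in \cite{cm,schw} for other models of selection. For the $N$-particle branching Brownian motion, Maillard \cite{maillard} obtained the fluctuations from suitable initial conditions, and Berestycki and Tough \cite{bt} proved a selection principle. In all of these works selection acts on the line. Berestycki and Zhao \cite{bz} treat particles in $\R^d$ ranked by a linear function or by their norm.

In this paper we establish all three features for the Fleming--Viot system in equilibrium, in every dimension and every cone as above. The limiting processes do not depend on the cone. The profile, the time scale and the coefficient of $\log\log N$ do, and we compute them. For $d\ge2$ we know of no earlier result on this equilibrium, even on its existence. Non-explosion is known in smooth domains \cite{vill} and in Lipschitz domains with a small Lipschitz constant \cite{bbf}; see \cite{ll} for recent work on explosion.

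\subsection{Main results}

Let $X^1(t),\dots,X^N(t)$ be the positions of the particles, and let $J(t)$ be the number of jumps in $(0,t]$.

\begin{Theo}\label{exist}
There is $N_0$, depending on $K$, such that the following holds for $N\ge N_0$. From any initial configuration, $J(t)<\infty$ for all $t$ almost surely, and the system has a unique stationary distribution.
\end{Theo}

The remaining theorems concern the stationary process, indexed by $t\in\R$. Let $\Omega=K\cap\{x_1<1\}$, and let $F=K\cap\{x_1=1\}$ be its top face. Let $\Lambda$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$ in $\Omega$. Let $\psi>0$ be the eigenfunction with $\int\psi^2=1$, extended by zero. By separation of variables near the vertex, there is $p\ge1$ such that
$$H(x)=\lim_{r\downarrow0}r^{-p}\psi(rx)$$
exists and is positive in $K$. The function $H$ is harmonic and homogeneous of degree $p$. Write $\sigma=-\partial_1\psi$ on $F$, and put
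$$I_0=\int_K H(x)e^{-x_1}\,dx,\qquad I_1=\int_\Omega\psi,\qquad s_0=\frac1{4\Lambda}\int_F\sigma^2\log\sigma .$$

One more constant comes from the critical travelling wave. This is the solution $\Phi$ of $\Phi''-2\Phi'+\Phi(1-\Phi)=0$ that increases from $0$ to $1$. It is classical that $\Phi(y)$ is asymptotic to a multiple of $|y|e^y$ as $y\to-\infty$ \cite{bramson}. Since $v=e^{-y}\Phi$ solves $v''=e^yv^2$, exactly one translate satisfies
\begin{equation}\label{wave}
\Phi(y)=-\alpha ye^y+\Phi_2(y),\qquad \Phi_2,\ \Phi_2',\ \Phi_2''=O(y^2e^{2y})\quad\text{as }y\to-\infty,
\end{equation}
with $\alpha>0$. We fix this translate and define
\begin{equation}\label{Ldef}
L=\log N+(d+p+1)\log\log N+\log\frac{\alpha}{I_0}-s_0,\qquad \lambda=\frac12+\frac{\Lambda}{L^2},\qquad T=\frac{L^3}{2\Lambda}.
\end{equation}

The next result describes the configuration. Let $Y(t)=\sum_i e^{X^i_1(t)}$.

\begin{Theo}\label{config}
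As $N\to\infty$, the following limits hold in probability for the weak topology:
$$\frac1N\sum_{i=1}^N\delta_{X^i(0)}\to\frac{H(x)e^{-x_1}}{I_0}\,dx,\qquad
\frac1{Y(0)}\sum_{i=1}^Ne^{X_1^i(0)}\delta_{X^i(0)/L}\to\frac{\psi(x)}{I_1}\,dx .$$
Moreover $Y(0)/(N\log^{d+p}N)\to I_1/I_0$ in probability.
\end{Theo}

The first limit is a quasi-stationary distribution with killing rate $\frac12$. It is minimal because $\frac12$ is the decay rate of the survival probability from a point \cite{gr}. For $d=1$, Theorem \ref{exist} and the first limit are in \cite{vill,tough}. The second limit is then $\frac\pi2\sin(\pi x)\,dx$, which answers the question in \cite{bbs15}. (The drift $-\sqrt2$ used there is obtained by scaling.)

The terms after $\log N$ in (\ref{Ldef}) become visible in the number of jumps. Let $\gamma_E$ be Euler's constant.

\begin{Theo}\label{flux}
The finite-dimensional distributions of $\big(\lambda\tau T-J(\tau T)/N,\ \tau\ge0\big)$ converge to those of the L\'evy process $\Upsilon$ with
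$$\log\E e^{iv\Upsilon(1)}=i\gamma_Ev+\int_0^\infty\big(e^{ivx}-1-ivx\big)\frac{e^x}{(e^x-1)^2}\,dx .$$
\end{Theo}

In particular, the flux per particle over a period of length $T$ is
$$\frac{J(T)}{NT}=\frac12+\frac{\Lambda}{\log^2N}-\frac{2\Lambda(d+p+1)\log\log N}{\log^3N}+O_P\Big(\frac1{\log^3N}\Big).$$
On the half-line, $\Lambda=\pi^2/2$ and $d+p+1$ is the familiar $3$. In a planar wedge of angle $\omega$ it is $3+\pi/\omega$, and in an orthant it is $2d+1$. For the quadrant with drift along the diagonal, $\Omega$ is a right isosceles triangle and $\Lambda=5\pi^2/4$.

A particle that jumps is regarded as a child of the particle on which it lands. Sample $n$ particles uniformly at time $0$. Let $\mathcal P_N(s)$ be the partition of $\{1,\dots,n\}$ in which two indices share a block when the two particles have the same ancestor at time $-sT$. In the Bolthausen--Sznitman coalescent \cite{bs}, any $k$ out of $b$ blocks merge at rate $(k-2)!(b-k)!/(b-1)!$.

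\begin{Theo}\label{gen}
The finite-dimensional distributions of $(\mathcal P_N(s),s\ge0)$ converge to those of the Bolthausen--Sznitman coalescent. For fixed $s>0$, the positions of the distinct ancestors at time $-sT$, divided by $L$, are asymptotically independent of each other and of $\mathcal P_N(s)$, with density $\psi^2$.
\end{Theo}

\subsection{Ideas behind the proofs}

The system has no monotone coupling, so we rely on martingales. Each particle is copied at the times given by a common clock $A(t)\approx J(t)/N$. After multiplication by $e^{-A(t)}$, sums over the particles follow the linear equation of a single killed Brownian motion. This is a standard device; see \cite{vill,tough}. The use of the ground state of a strip to measure a population goes back to \cite{kesten,bbs13}.

The first task is to locate the equilibrium. A bounded subsolution shows that the mean rate of the clock is at most $\frac12+O(L^{-2})$. Therefore little of the mass $Y$ can be lost in time $L^2$, and so a positive fraction of it lies far from the boundary and far below height $\log Y$. If $Y$ were too large, this part would produce more than $N$ descendants. Once $\log Y$ is known up to $o(L)$, two linear approximations enclose the configuration, and Theorem \ref{config} follows.

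For Theorems \ref{flux} and \ref{gen} we use a product $\prod_i(1-w_\theta(X^i))$, where $w_\theta$ is an approximate solution of the stationary FKPP equation in the cone. Such products are martingales for branching Brownian motion \cite{neveu}, and the travelling wave is also used to compute Laplace transforms in \cite{ms}. Here the clock is random and depends on the particles. We compensate by letting the clock drive the parameter $\theta$, which is close in spirit to the random barrier of \cite{maillard}. The product is then almost a martingale. Its values at two times give the Laplace transform of a stable subordinator, from which the coalescent is obtained as in \cite{blg}.

\subsection{Heuristic derivation of $L$}

Suppose that the particles are confined below height $L$. Their density should be close to $I_0^{-1}NL^pe^{-x_1}\psi(x/L)$, where the factor $L^p$ makes the total mass equal to $N$. The top face has area of order $L^{d-1}$, so particles reach it at a rate of order $NL^{d+p-2}e^{-L}$. Moving the top face by a bounded distance changes the eigenvalue $\Lambda/L^2$ by order $L^{-3}$. The two rates balance when $e^L\approx NL^{d+p+1}$. A particle that reaches the top face at $L\xi$ has reproductive value proportional to $\sigma(\xi)$, so the effective height varies along the face by $-\log\sigma$. Averaging with the weight $\sigma^2$ gives $-s_0$.

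\subsection{Discussion and open problems}

\emph{The long-run flux.} Theorem \ref{flux} is a statement in distribution. It suggests that $\lim_{t\to\infty}J(t)/Nt$ equals $\lambda-(\gamma_E+o(1))/T$. This would need uniform integrability, which we do not prove.

\emph{Other domains.} We use convexity and the exact scaling of the cone. In a paraboloid the ground state should concentrate near the top face, and we expect different powers of $\log N$.

\emph{Selection on several traits.} One can run the $N$-particle branching Brownian motion with a fitness such as $\min(x_1,x_2)$, whose level sets bound cones. We expect the same $\Lambda$ and $p$ to govern its speed. There the boundary moves at random, and our proof does not apply.

\section{Preliminary Estimates}

The constants $c,C>0$ depend only on $K$ unless a subscript indicates otherwise. Limits are as $N\to\infty$, and ``whp'' means with probability tending to one. We write $X_N=O_P(r_N)$ if $X_N/r_N$ is tight, and $X_N=o_P(r_N)$ if it tends to zero in probability. Put
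$$\cL=\tfrac12\Delta-\partial_1,\qquad \Omega_\ell=\ell\,\Omega,\qquad \lambda(\ell)=\frac12+\frac\Lambda{\ell^2},\qquad \phi_\ell(x)=e^{x_1}\psi(x/\ell),$$
so that $\cL\phi_\ell=-\lambda(\ell)\phi_\ell$ in $\Omega_\ell$. Let $S_t(f)=\sum_if(X^i(t))$ and $\bar S_t=S_t/N$. Define the clock and its centered versions by
$$A(t)=J(t)\log\frac N{N-1},\qquad a(t)=A(t)-\lambda t,\qquad \beta(t)=e^{-a(t)} .$$
We also fix
$$t_0=L^2\log L,\qquad D=L^{2/3}\log^2L,\qquad \ell_\pm=L\pm10D .$$
The filtration $(\cF_t)$ may include auxiliary variables that are independent of the future motion.

\subsection{The truncated cone}

Let $\sP_s$ be the Dirichlet semigroup of $\frac12\Delta$ in $\Omega$. Write its kernel as $e^{-\Lambda s}\psi(\xi)\psi(\eta)k_s(\xi,\eta)$.

\begin{Lemma}\label{facts}
There is $\gamma<\infty$ such that the following hold.
\begin{enumerate}
\item[(a)] For $s\ge\frac12$, we have $c\le k_s\le C$ and $|k_s-1|+|\partial_sk_s|\le Ce^{-cs}$. For $s\le1$, we have $k_s+|\partial_sk_s|\le Cs^{-\gamma}e^{-c|\xi-\eta|^2/s}$.
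\item[(b)] In any convex domain, the Dirichlet heat semigroup does not increase the Lipschitz constant of a function vanishing on the boundary. Also $\Lip(\sP_s\varphi)\le Cs^{-1/2}\|\varphi\|_\infty$ for $s\le1$. In particular $\psi$ is Lipschitz.
\item[(c)] $c\dist(\xi,\partial\Omega)^\gamma\le\psi(\xi)\le C|\xi|^p$ in $\Omega$. If $d\ge2$, then $\psi(\xi)\le C(1-\xi_1)\dist(\xi,\partial F)^c$, where $\partial F$ is the relative boundary of $F$.
\item[(d)] $\int_F\sigma^2=4\Lambda$.
\item[(e)] For $b\in C_c^\infty(K)$ there is a function $u$, linear in $b$, Lipschitz on $\overline\Omega$ and smooth in $\Omega$, with
$$|u-b|\le C_b\psi,\qquad (\tfrac12\Delta+\Lambda)u=\Big(\tfrac12\int_Fb\,\sigma\Big)\psi .$$
There is also a function $u_0\ge1$ with the same regularity, equal to $1$ on $\partial\Omega$, with $(\frac12\Delta+\Lambda)u_0=\Lambda I_1\psi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
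(a) The bounds for $s\ge\frac12$ express intrinsic ultracontractivity of bounded Lipschitz domains \cite{ds}. The Gaussian bound on $k_s$ holds in all bounded inner uniform domains \cite{lsc}. The spectral theorem then bounds $|\partial_s^2k_s|$ by a power of $1/s$. Interpolation on $[s,2s]$ gives the bound on $\partial_sk_s$.

(b) The distance to the boundary is concave, hence superharmonic. So the evolved function is at most $\Lip(\varphi)$ times this distance. Running two Brownian motions in parallel until one of them exits gives the first claim. By comparison with a half-space, the probability of surviving for time $s$ is at most $s^{-1/2}$ times the distance to the boundary. The interior gradient estimate now gives the second claim.

(c) The lower bound follows from a Harnack chain, and $\psi\le C|\xi|^p$ from separation of variables. Each point of $\partial F$ lies on the ridge of a wedge of angle $\pi-c$ that contains $\Omega$ and has one side in $\{x_1=1\}$. Since $\psi\le C\sP_11$, the last bound follows from the survival probability in that wedge.

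(d) This is Rellich's identity $\int_{\partial\Omega}(\xi\cdot n)|\nabla\psi|^2=4\Lambda$. It is valid because $\psi\in H^2(\Omega)$ in a convex domain \cite{grisvard}. Here $\xi\cdot n$ is $1$ on $F$ and $0$ on the rest of the boundary.

(e) Let $\mathsf R\varphi=\int_0^\infty e^{\Lambda s}\sP_s(\varphi-\langle\varphi,\psi\rangle\psi)\,ds$ for bounded $\varphi$. By (a) and (b), $\mathsf R\varphi$ is Lipschitz and vanishes on $\partial\Omega$, and $(\frac12\Delta+\Lambda)\mathsf R\varphi=\langle\varphi,\psi\rangle\psi-\varphi$. Take $\varphi=(\frac12\Delta+\Lambda)b$ and $u=b+\mathsf R\varphi$. Green's formula gives $\langle\varphi,\psi\rangle=\frac12\int_Fb\sigma$. Near the support of $b$ we have $\psi\ge c_b\dist(\cdot,\partial\Omega)$ by Hopf's lemma, so $|\mathsf R\varphi|\le C_b\psi$ there. Away from that support the same bound follows from (a). Finally $\mathsf R1\ge-C\psi$ by (a), and we take $u_0=1+\Lambda(\mathsf R1+C\psi)$.
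\end{proof}

\subsection{Keeping away from the boundary}

Let $\sd(x)=\dist(x,K^c)$ and $\varrho=\sd\wedge1$. We need a regularized distance in the sense of \cite{lieb}. Let $\sd_t$ be a mollification of $\sd$ at radius $t$. Let $\chi_0$ be smooth and nondecreasing, equal to $0$ below $2$ and to $1$ above $3$. Put $\tilde\sd=\int_0^\infty\chi_0(\sd_t/t)\,dt$.

Only $t\in[\sd/4,\sd]$ contributes to the derivatives. Hence $\sd/4\le\tilde\sd\le\sd$, $|\nabla\tilde\sd|\le C$ and $|\nabla^2\tilde\sd|\le C/\sd$. Fix $\mathbf e\in K$ with $\sd(\mathbf e)=1$. As $\sd$ is superadditive on $K$, we have $\mathbf e\cdot\nabla\tilde\sd\ge\int\chi_0'(\sd_t/t)\,dt/t\ge c$.

We can therefore fix $\mu\ge d+\gamma+2$ so large that $\cL(\tilde\sd^\mu)\ge0$ where $\tilde\sd\le1$. Truncating $\tilde\sd^\mu$ smoothly, we obtain $h_0$ with
$$c\varrho^\mu\le h_0\le C\varrho^\mu,\qquad |\nabla h_0|\le C\varrho^{\mu-1},\qquad \cL h_0\ge-Ch_0 .$$
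Put $W(t)=\bar S_t(\varrho^{1/2})^{1/4}\,\bar S_t(h_0)^{-3}$. Note that $W\ge c\,\bar S(h_0)^{-2}\ge c^2$.

\begin{Lemma}\label{lyap}
For large $N$ and any initial configuration, there are finitely many jumps in bounded time, and
$$\E\Big[W(t)+\int_0^t\big(W(s)+\bar S_s(\varrho^{-3/2})\big)\,ds+\int_0^tW(s-)\,dA(s)\Big]\le C\big(W(0)+t\big).$$
\end{Lemma}

\begin{proof}
Between jumps the particles are independent, so two of them never hit $\partial K$ together. By concavity, $\sd(X^i)$ is then a Brownian motion, plus a drift bounded by $1$, minus an increasing process. So the drift of $\varrho(X^i)^{1/2}$ is at most $C\varrho^{1/2}-\frac1{16}\varrho^{-3/2}$.

Let $\rho=S(\varrho^{-3/2})/S(\varrho^{1/2})$ and $r=\bar S(\varrho^\mu)^{1/\mu}$. The inequality between power means gives $\rho\ge r^{-2}$. The quadratic variation of $\log S(\varrho^{1/2})$ grows at rate at most $S(\varrho^{-1})/S(\varrho^{1/2})^2\le\rho$. That of $\log S(h_0)$ grows at rate at most
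$$C\,\frac{S(\varrho^{2\mu-2})}{S(\varrho^\mu)^2}\le C\,S(\varrho^\mu)^{-2/\mu}\le CN^{-2/\mu}\rho .$$
Since $z\mapsto z^{1/4}$ is concave, It\^o's formula bounds the drift of $W$ by $W(C-\rho/64+CN^{-1/\mu}\rho)$. When $\rho$ is bounded, so is $W\le Cr^{-3\mu}$. For large $N$ the drift is thus at most $C-W(1+\rho/200)$.

A jump onto particle $j$ multiplies $W$ by $(1+\omega_j)^{1/4}(1+\omega_j')^{-3}\le1+\omega_j/4-\omega_j'/2$. Here $\omega_j$ and $\omega_j'$ are the shares of $j$ in $S(\varrho^{1/2})$ and $S(h_0)$. Both sum to one over the $N-1$ possible targets. So the mean change of $W$ is at most $-W/(4(N-1))\le-W\Delta A/4$.

As $W\rho\ge c\bar S(\varrho^{-3/2})$, localization and Fatou's lemma give the stated bound for the process stopped at its $n$th jump. Since $W\ge c^2$, the expected number of jumps by time $t$ is bounded uniformly in $n$. Now let $n\to\infty$.
\end{proof}

\subsection{Linear martingales}

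A \emph{family} $\cB$ consists of an $\cF_0$-measurable set of particles and their descendants. We write $S^\cB_t$ for the sum over $\cB$. Suppose that $f(t,\cdot)$ vanishes on $\partial K$. A jump multiplies $S^\cB(f)$ by $N/(N-1)$ on average, and multiplies $\beta$ by $(N-1)/N$. Hence
\begin{equation}\label{lin}
d\big(\beta S^\cB(f)\big)=\beta S^\cB\big((\partial_t+\cL+\lambda)f\big)\,dt+d\cM,\qquad
d\langle \cM\rangle\le\beta_-^2\big(S(|\nabla f|^2)\,dt+S_-(f^2)\,dA\big),
\end{equation}
where $\cM$ is a local martingale. If instead $f\ge0$ on $\partial K$, there is an additional nonincreasing term. In particular
$$V(t)=e^{t/2-A(t)}\,Y(t)/Y(0)$$
is a positive supermartingale. For a standard Brownian motion $B$, put
\begin{align}
P^\ell_tf(x)&=e^{(\lambda-1/2)t}e^{x_1}\E_x\big[e^{-B_1(t)}f(B(t));\ B\text{ stays in }\Omega_\ell\text{ up to time }t\big]\nonumber\\
&=e^{(\lambda-\lambda(\ell))t}\phi_\ell(x)\,\ell^{-d}\int k_{t/\ell^2}(x/\ell,y/\ell)f(y)e^{-y_1}\psi(y/\ell)\,dy .\label{semi}
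\end{align}
This is the semigroup of $\cL+\lambda$ killed on $\partial\Omega_\ell$. Let $\zeta_\ell$ be the first time that a particle has $x_1\ge\ell$. Applying (\ref{lin}) to $P^\ell_{t-s}f$, first for smooth $f$ of compact support, we get for all $f\ge0$
\begin{equation}\label{FM}
\E\big[\beta(t)S_t(f);\ t<\zeta_\ell\,\big|\,\cF_0\big]\le S_0(P_t^\ell f).
\end{equation}

Below a suitable height, the linear equation is very accurate. Let $m\ge\log N$ be $\cF_0$-measurable, and let $\ell=m-10D$. Color the particles in $\Omega_\ell$ blue at time $0$ and the others red. A blue particle turns red when it reaches $x_1=\ell$. A red particle turns blue when it reaches $x_1=\ell-1$. A particle that jumps takes the color of its parent.

An \emph{entry} is a pair $(s,x)$ such that a particle turns blue at time $s$ and position $x$, or such that $s=0$ and $x$ is the position of a blue particle. For a family $\cB$, possibly the whole population, put
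$$\cE_t(f)=\beta(t)S_t^{\cB,\mathrm{blue}}(f)-\sum_{\text{entries of }\cB,\ s\le t}\beta(s)P^\ell_{t-s}f(x).$$
Let $\zeta'$ be the first time that $|a|>D$ or $Y>e^{m+D}$.

\begin{Lemma}\label{noise}
Let $f=e^{x_1}\varphi$, where $\varphi$ is $\cF_0$-measurable and vanishes outside $\Omega_\ell$. The following hold for large $N$.
\begin{enumerate}
\item[(a)] Suppose that $\|\varphi\|_\infty+\Lip(\varphi)\le L^{40}$, and that either $t\le L^2$, or $m=L$ and $t\le L^4$. Then $\E[e^{-m}|\cE_t(f)|;\,t\le\zeta']\le e^{-3D}$.
\item[(b)] Suppose that $m=L$, and that either $f=\phi_\ell$, or $\varphi\in C_c^\infty(\Omega_\ell)$ has $C^3$ norm at most $L^{35}$. Then $\E\sup_{t\le\zeta'\wedge L^4}|\cE_t(f)|\le e^{L-3D}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply (\ref{lin}) to the blue particles of $\cB$, with the function $P^\ell_{t-s}f$. Nothing changes when a particle turns red, and each entry adds one term. So $\cE_t(f)$ is the value at time $t$ of a local martingale started from $0$.

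By Lemma \ref{facts}(a) and (b), $|P_u^\ell f|+|\nabla P_u^\ell f|\le L^{41}e^{x_1}$ for $u\le t$. When $m=L$, this uses $\lambda(\ell)\ge\lambda$. Up to $t\wedge\zeta'$, the predictable quadratic variation is therefore at most $L^{90}e^{2D}e^{\ell}e^{m+D}=L^{90}e^{2m-7D}$. This proves (a), with room for a power of $L$.

For (b), let $\tilde f=(\cL+\lambda)f$ in $\Omega_\ell$, to which (a) applies. Then $\cE_t(f)=\cM(t)+\int_0^t\cE_u(\tilde f)\,du$, where $\cM$ is the martingale in (\ref{lin}) for $f$ itself. Its quadratic variation obeys the same bound, and Doob's inequality gives the result.
\end{proof}

\section{Existence and configuration of the equilibrium}

We do not yet know that an equilibrium exists, so we first work with time averages. For each $N$, fix any configuration $\mathbf x$. Let $\pi_n$ be the law of the system started from $\mathbf x$ and observed at a uniform time in $[0,n]$. In Lemma \ref{crude} and Proposition \ref{height}, the initial law is $\pi_n$ with $n\ge n_0(N,\mathbf x)$. The estimates are uniform in $\mathbf x$ and in such $n$.

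\subsection{A first bound for the clock}

\begin{Lemma}\label{crude}
We have
$$\E\bar S_0(\varrho^{-3/2})\le C,\qquad \E|\log V(L^2)|\le C,\qquad \E\sup_{t\le t_0}|a(t)|\le CL^{2/3}\log L .$$
\end{Lemma}

\begin{proof}
Average Lemma \ref{lyap} over the starting time. For large $n$ this gives the first bound. It also gives $\E W(t)\le C$ for $t\le L^3$, and $\E\int_0^{L^3}W(s-)\,dA(s)\le CL^3$.

Let $L^{2/3}\le\ell\le L/10$, and define
$$h(x)=\int_K\phi_\ell(x-z)\,dz .$$
This function vanishes outside $K$ because $K+K\subset K$. It has bounded second derivatives, since $\phi_\ell$ is Lipschitz and $\nabla\one_K$ is a uniformly locally finite measure. We have $(\cL+\lambda(\ell))\phi_\ell\ge0$ as a distribution on $\R^d$, so $\cL h\ge-\lambda(\ell)h$. Also $h+|\nabla h|\le C\ell^de^\ell$. By Lemma \ref{facts}(c), $h(x)\ge\int_{|z|<\varrho(x)}\phi_\ell\ge c\ell^{-\gamma}h_0(x)$.

Let $U=\log S(h)$. The continuous part of $U$ has quadratic variation growing at rate $S(|\nabla h|^2)/S(h)^2\le N^{-3/4}W$. The share $\omega_j$ of each particle in $S(h)$ is also at most $N^{-3/4}W$. A jump increases $U$ by $\log(1+\omega_j)$. This has mean at least $(1-\max_j\omega_j)\Delta A$ and second moment at most $2\max_j\omega_j\,\Delta A$. By It\^o's formula and Doob's inequality,
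\begin{equation}\label{U}
U(t)-U(0)=A(t)-\lambda(\ell)t+R(t)+E(t),\qquad \E\sup_{t\le L^3}|E(t)|\le1,
\end{equation}
where $R$ is nondecreasing and $R(0)=0$.

Under $\pi_n$, the mean increment of a function $\Theta$ of the configuration over $[0,t]$ is
$$\frac1n\Big(\int_n^{n+t}-\int_0^t\Big)\E_{\mathbf x}\Theta(s)\,ds .$$
Now $U$ is bounded above and $\log Y$ is bounded below. Both are integrable, by Lemma \ref{lyap} and because $\E V\le1$. So for large $n$ and $t\le L^3$, we have $\E[U(t)-U(0)]\le1$ and $\E[\log Y(t)-\log Y(0)]\ge-1$.

The first inequality, with $\ell=L/10$, gives $\E A(t)\le t/2+Ct/L^2+2$. Together with the second, it gives $\E\log V(L^2)\ge-C$. Since $\E V\le1$, this proves the second bound of the lemma. The inequality $\E\log V(t)\le0$ also gives $\E A(t)\ge t/2-1$.

Now take $\ell=L^{2/3}$. By (\ref{U}), $\E R(t_0)\le\Lambda t_0/\ell^2+3$. We always have $U\le\log N+2\ell$. In the other direction, Jensen's inequality gives
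$$\E\max_{k\le t_0}(\log N-U(k))^+\le\log\Big(1+\sum_{k\le t_0}\E\,\bar S_k(h)^{-1}\Big)\le C\log L,$$
where $k$ runs over integers. By (\ref{U}), $U(t)\ge U(k)-1-2\sup|E|$ for $t\in[k,k+1]$. Hence $\E\sup_{t\le t_0}|U(t)-U(0)|\le C\ell$. Solving (\ref{U}) for $A(t)$ gives the last bound.
\end{proof}

\subsection{An upper bound for $Y$, and the proof of Theorem \ref{exist}}

\begin{Prop}\label{height}
We have $\sup_{t\le t_0}\big(|a(t)|+(\log Y(t)-L)^+\big)=o_P(D)$.
\end{Prop}

\begin{proof}
Let $m=\log Y(0)$. By Lemma \ref{crude}, $\sup_{t\le t_0}|a(t)|=o_P(D)$. As $V$ is a supermartingale, $\sup_{t\le t_0}\log Y(t)\le m+o_P(D)$. It remains to show that $m\le L+o_P(D)$.

Give particle $i$ the weight $\omega_i=e^{X_1^i(0)-m}$. Call it \emph{deep} if its distance from $\partial\Omega_{m+D}$ at time $0$ is at least $L^{0.9}$. Let $\varpi$ be the total weight of the deep particles. By (\ref{FM}) and comparison with a half-space,
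$$\E[V(L^2);\,L^2<\zeta_{m+D}\,|\,\cF_0]\le\varpi+L^{-0.1}.$$
Whp $\zeta_{m+D}>L^2$, and $1/V(L^2)$ is tight by Lemma \ref{crude}. Therefore $1/\varpi$ is tight.

Let $\ell=m-10D$ and $r=L^{2/3}$. For a deep particle at $x$, let $x'=(1-2L/x_1)^+x+2r\mathbf e$. Then $|x-x'|\le CL$ and $\sd(x')\ge2r$. The ball of radius $r$ around $x'$ lies below the height $m'=(m-2L)^++Cr$. By convexity, the $r$-neighborhood of the segment $[x,x']$ lies in $\Omega_\ell$.

By the Cameron--Martin formula, a Brownian motion from $x$ stays within $r$ of the point that crosses this segment at constant speed in time $L^2$, with probability at least $ce^{-CL^2/r^2}=ce^{-Cr}$. So the function $f=e^{x_1}\min(\varrho,m'+1-x_1)^+$ satisfies $P^\ell_{L^2}f(x)\ge ce^{x_1-Cr}$. Lemma \ref{noise}(a) now gives, whp,
$$\beta(L^2)\,Ne^{m'+1}\ge\beta(L^2)S_{L^2}(f)\ge c\varpi e^{m-Cr}-e^{m-2D}.$$
Thus $m\le\log N+(m-2L)^++o_P(D)$. This rules out $m>2L$ whp, and then gives the claim.
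\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Non-explosion is part of Lemma \ref{lyap}. Fix a large $N$. For all large $n$, Proposition \ref{height} gives $\pi_n(\log Y\le2L)\ge\frac34$. By Lemma \ref{crude}, the $\pi_n$-probability that some particle is within $r$ of $\partial K$ is at most $CNr^{3/2}$. So there is a compact $\mathcal C\subset K^N$ with $\pi_n(\mathcal C)\ge\frac12$ for all large $n$. We may assume that $\mathcal C$ has nonempty interior.

Paths without jumps give the transition kernel a component with a positive continuous density. Hence the chain observed at integer times is irreducible and aperiodic, and compact sets are small. The probability of being in $\mathcal C$ at time $t\in[1,2]$, starting from $\mathcal C$, is also bounded below. So the probability that the chain is in $\mathcal C$ does not tend to zero.

A null recurrent or transient chain cannot have this property \cite[Chapter 18]{mt}. Hence there is a unique invariant law $\pi$. By uniqueness it is invariant for the process in continuous time.
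\end{proof}

For $\pi$-almost every $\mathbf x$, we have $\pi_n\to\pi$ in total variation \cite[Chapter 13]{mt}. So Lemma \ref{crude} and Proposition \ref{height} hold in equilibrium. \emph{From now on the process is stationary.}

\subsection{Proof of Theorem \ref{config}}

Let $Z(t)=S_t(\phi_L)$. The \emph{weight} of a family is $q^\cB(t)=S^\cB_t(\phi_L)/Z(t)$. We prove Theorem \ref{config} together with the following facts, which are needed later.

\begin{Prop}\label{good}
In probability, $\beta(t_0)\to1$ and $I_0Z(0)/(NL^{d+p})\to1$. For any choice of families $\cB=\cB_N$, we have $S^\cB_{t_0}(1)/N-q^\cB(t_0)\to0$ in probability.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{config} and Proposition \ref{good}]
Write $Y=Y(0)$ and $Z=Z(0)$. By Proposition \ref{height}, whp $\zeta_{\ell_+}>t_0$. By (\ref{FM}) and Lemma \ref{facts}(a),
$$\E[YV(L^2);\,L^2<\zeta_{\ell_+}\,|\,\cF_0]\le CS_0(\phi_{\ell_+}).$$
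As $1/V(L^2)$ is tight, $Y=O_P(S_0(\phi_{\ell_+}))$. Since $\psi$ is Lipschitz, $|\phi_{\ell_\pm}-\phi_L|\le CDe^{x_1}/L$. It follows that
\begin{equation}\label{compare}
N\le Y=O_P(Z),\qquad S_0(|\phi_{\ell_\pm}-\phi_L|)=o_P(Z).
\end{equation}

Let $\varphi$ be continuous, bounded, and bounded below by a positive constant. We treat two cases together:
$$f=\varphi,\quad I(f)=L^{-d-p}\int_K\varphi He^{-x_1};\qquad\text{or}\qquad f=e^{x_1}\varphi(x/L),\quad I(f)=\int_\Omega\varphi\psi .$$
We have $t_0/L^2\to\infty$ and $(\lambda-\lambda(\ell_\pm))t_0\to0$. So (\ref{semi}), Lemma \ref{facts}(a),(c) and dominated convergence give, uniformly in $x$,
$$P_{t_0}^{\ell_\pm}f=(1+o(1))I(f)\phi_{\ell_\pm}.$$
The same holds for nonzero $\varphi\ge0$ in $C_c^\infty(K)$ in the first case, or in $C_c^\infty(\Omega)$ in the second.

Apply Lemma \ref{noise}(a) with $m=L$ to such compactly supported functions, and keep only the entries at time $0$. The error $e^{L-3D}$ is $o_P(I(f)Z)$ by (\ref{compare}). Approximating $\varphi$ from below, we obtain for any family
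\begin{equation}\label{lower}
\beta(t_0)S^\cB_{t_0}(f)\ge I(f)\big(S_0^\cB(\phi_L)-o_P(Z)\big).
\end{equation}

On the other hand, (\ref{FM}) shows that the nonnegative variable
$$\frac{\beta(t_0)S_{t_0}(f)\one_{\{t_0<\zeta_{\ell_+}\}}}{I(f)S_0(\phi_{\ell_+})}$$
has mean at most $1+o(1)$. By (\ref{lower}) it is at least $1-o_P(1)$. So it tends to $1$ in probability. Applying (\ref{lower}) to $\cB$ and to its complement, we conclude that
$$\beta(t_0)S^\cB_{t_0}(f)=I(f)Z\big(q^\cB(0)+o_P(1)\big).$$

By linearity the conclusion extends to all bounded continuous $\varphi$, with the error measured against the value of $I(f)Z$ for $\varphi=1$. Taking ratios gives Theorem \ref{config} at time $t_0$, hence at time $0$.

Now take $f=1$ and $f=\phi_L$, for which $I(f)=I_0L^{-d-p}$ and $I(f)=1$. This gives the limit of $Z(t_0)$, hence that of $Z(0)$ by stationarity, and then $\beta(t_0)\to1$. It also shows that $S_{t_0}^\cB(1)/N$ and $q^\cB(t_0)$ are both $q^\cB(0)+o_P(1)$.
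\end{proof}

By (\ref{Ldef}), these results say that at any fixed time
\begin{equation}\label{norm}
\alpha e^{-s_0}Le^{-L}Z\to1\ \text{ in probability},\qquad e^{-L}Y\le C/L\ \text{ whp}.
\end{equation}
The measure $Z^{-1}\sum_i\phi_L(X^i)\delta_{X^i/L}$ converges to $\psi^2\,dx$. In particular, the largest weight of a single particle tends to zero.

\section{Flux and genealogy}

Theorems \ref{flux} and \ref{gen} both follow from the next result.

\begin{Prop}\label{main}
Let $0<\tau\le\frac1{16}$ and $G=\exp\big(-\int_0^{\tau T}e^{\tau-t/T}\,da(t)\big)$. Then $\sup_{t\le\tau T}|a(t)|$ is tight. Divide the particles at time $0$ into $k$ families, with weights $q_1(t),\dots,q_k(t)$. For all $\theta_1,\dots,\theta_k>0$,
$$\E\Big[\exp\Big(-G\sum_j\theta_jq_j(\tau T)\Big)\,\Big|\,\cF_0\Big]-\exp\Big(-\sum_j\theta_j^{\,e^{-\tau}}q_j(0)\Big)\to0\quad\text{in probability.}$$
\end{Prop}

By stationarity we may prove this on the interval $[t_0,t_1]$, where $t_1=t_0+\tau T$, with families formed at time $t_0$. Fix a large constant $M$. From here on,
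$$\ell=L+M,\qquad \xi=x/\ell,\qquad y=x_1-\ell .$$
The constants $C$ do not depend on $M$. With $u_0$ from Lemma \ref{facts}(e), extended by $1$, put
$$\hat\phi(x)=e^{x_1-L}\big(\ell\psi(\xi)+u_0(\xi)\big),\qquad \hat Z(t)=S_t(\hat\phi).$$
Let $\zeta$ be the first time $t\ge t_0$ such that
$$a(t)\ge M/2,\qquad\text{or}\qquad\beta(t)\hat Z(t)\ge e^{M/8},\qquad\text{or}\qquad t=t_1 .$$
Before $\zeta$ we have $e^{-L}Y\le\hat Z\le e^{5M/8}$, so all particles are in $\Omega_\ell$. By (\ref{norm}) and Proposition \ref{good}, whp $\zeta>t_0$ and $\beta(t_0)\hat Z(t_0)\le C$.

In $\Omega_\ell$ we have $(\cL+\lambda(\ell))\hat\phi\le CL^{-3}\hat\phi$, and $\lambda-\lambda(\ell)\le M/T$. So $\beta(t)\hat Z(t)e^{-(M+C)(t-t_0)/T}$, stopped at $\zeta$, is a supermartingale. As $\tau\le\frac1{16}$,
\begin{equation}\label{stop1}
\limsup_{N\to\infty}\P\big(\beta(\zeta)\hat Z(\zeta)\ge e^{M/8}\big)\le Ce^{-M/16}.
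\end{equation}

\subsection{Regularity of the clock}

For $f\ge0$, let $\mathcal T(f)=\int_{t_0}^\zeta S_t(e^{x_1-L}f)\,dt$.

\begin{Lemma}\label{occ}
For $1\le r\le L$,
$$\mathcal T(1)=O_P(L^2),\qquad \mathcal T(e^{y/2})=O_P(1),\qquad \mathcal T\big(\one_{\{\ell\psi(\xi)\le r\}}\big)=O_P\big(L+L^2(r/L)^{1+1/\gamma}\big).$$
Suppose that $E\subset\Omega$ is a fixed set whose sections $E\cap\{\xi_1=s\}$ have measure at most $\eps$ for $s$ near $1$. Then whp $\E[\mathcal T(e^{y/2}\one_E(\xi))\,|\,\cF_{t_0}]\le C_M\eps$.
\end{Lemma}

\begin{proof}
Before $\zeta$ we have $\beta\ge e^{-M/2}$. Apply (\ref{FM}) from time $t_0$, using the first line of (\ref{semi}) for times up to $L^2$ and the second line afterwards. By (\ref{norm}), whp
$$\E[\mathcal T(f)\,|\,\cF_{t_0}]\le\frac{C_M}L\Big(\sup_x\E_x\int_0^{L^2}f(B(t))\one_{\{B\text{ is in }\Omega_\ell\text{ up to }t\}}\,dt+L^{3-d}\int f(x)\psi(x/\ell)\,dx\Big).$$
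The supremum is at most $L^2$ if $f\le1$. It is at most $8$ if $f\le e^{y/2}$, by It\^o's formula for $e^{y/2}$. For the integral, use $\psi(\xi)\le C|y|/L$. Also use that $\{\psi\le s\}\cap\Omega$ has volume at most $Cs^{1/\gamma}$, by Lemma \ref{facts}(c).
\end{proof}

\begin{Lemma}\label{clock}
There is an adapted, continuously differentiable process $\bar a$ such that the following hold whp.
\begin{enumerate}
\item[(a)] On $[t_0,\zeta]$, we have $|a-\bar a|\le L^{-4}$, $a\ge-M/8-C$ and $|\bar a'|\le C_ML^{-2}$. Also $\int_{t_0}^\zeta|\bar a'|\le C_MD$.
\item[(b)] If $a(\zeta)\ge M/2$, then there is $t\in[t_0,\zeta]$ such that
$$a(t)\ge M/2-C,\qquad \ell e^{-L}S_t(\phi_\ell)\le C,\qquad e^{-L}Y(t)\le C_M/D .$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Use the coloring of Lemma \ref{noise} for the whole population from time $0$, with $m=L$. The level is then $\ell_-$. Let $\kappa=\lambda(\ell_-)-\lambda$, which is of order $D/L^3$.

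Choose a smooth $f_*$ with $0\le f_*\le1$ and compact support in $\Omega_{\ell_-/2}$. We require that $f_*=1$ where $\sd\ge L^{-10}$ and $x_1\le\ell_-/2-1$, and that its $C^3$ norm is at most $CL^{30}$. Let
$$I_*=\ell_-^{-d}\int f_*(x)e^{-x_1}\psi(x/\ell_-)\,dx\sim I_0L^{-d-p}.$$
Give the entry $(s,x)$ the mass $\nu_{s,x}=I_*\beta(s)\phi_{\ell_-}(x)/N$. Summing over the entries with $s\le t$, put
$$z(t)=\sum e^{-\kappa(t-s)}\nu_{s,x},\qquad
\bar\beta(t)=\frac1N\sum\beta(s)P^{\ell_-}_{t-s}f_*(x)=\sum e^{-\kappa(t-s)}\nu_{s,x}\,j_x\Big(\frac{t-s}{\ell_-^2}\Big).$$
By (\ref{semi}), $j_x(v)$ is an average of $k_v(x/\ell_-,\eta)$ over points $\eta$ with $\eta_1\le\frac12$. We take $\bar a=-\log\bar\beta$ on the event that $z(0)>0$. Note that $z(0)\to1$ in probability, by (\ref{compare}) and Proposition \ref{good}.

\emph{Deterministic bounds.} Let $t\ge t_0$. For each entry, either the argument of $j_x$ exceeds $1$, or $x_1=\ell_--1$. By Lemma \ref{facts}(a), in both cases $j_x\le C$ and $|j_x'(v)|\le Ce^{-cv}$. In the second case $j_x$ and $j_x'$ vanish at $0$. Also $j_x(v)\ge c$ for $v\ge1$. Therefore
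\begin{equation}\label{det}
c\,z(t-L^2)\le\bar\beta(t)\le Cz(t),\qquad |\bar\beta'(t)|\le CL^{-2}z(t),\qquad z(t+s)\ge e^{-\kappa s}z(t).
\end{equation}
The total mass of the entries in $(t_0,t]$ is $z(t)-z(t_0)+\kappa\int_{t_0}^tz$. Integrating the bound on $j_x'$ term by term, we get for $t\le t_1$
\begin{equation}\label{TV}
\int_{t_0}^t|\bar\beta'|\le C(1+\kappa T)\sup_{[t_0,t]}z\le CD\sup_{[t_0,t]}z .
\end{equation}

\emph{Proof of (a).} By Proposition \ref{height}, whp $\zeta'>t_0$. By Lemma \ref{noise}(b), whp for all $t\le\zeta'\wedge t_1$,
\begin{equation}\label{approx}
|\bar\beta(t)-\beta(t)\bar S_t(f_*)|\le e^{-2D},\qquad |z(t)-I_*\beta(t)\bar S_t^{\,\mathrm{blue}}(\phi_{\ell_-})|\le e^{-2D}.
\end{equation}
Now $\psi(x/\ell_-)$ is at most $C$ times the probability that $B$ stays in $\Omega_{\ell_-}\subset\Omega_\ell$ for time $L^2$. By Lemma \ref{facts}(a), it is thus at most $C\psi(x/\ell)$. Since $I_*/N$ is of order $Le^{-L}$, this gives $I_*\phi_{\ell_-}/N\le C\hat\phi$. A jump at most doubles $\hat Z$. Hence $z\le Ce^{M/8}$ and $\bar\beta\le Ce^{M/8}$ on $[t_0,\zeta\wedge\zeta']$.

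Consider the times $t_0+kL^{-5}\le t_1$, of which there are at most $CL^8$. By Lemma \ref{crude} and Markov's inequality, whp at each of them the fraction of particles with $\sd<L^{-10}$ is at most $L^{-5}$. Up to $\zeta'$, the bound on $Y$ shows that the fraction with $x_1>\ell_-/2-1$ is also at most $L^{-5}$. So $\bar S(f_*)\ge1-2L^{-5}$ at these times.

Let $t\in[t_0,\zeta\wedge\zeta']$, and let $t'\le t$ be the last of these times. Since $A$ is nondecreasing, (\ref{det}) and (\ref{approx}) give
$$\bar\beta(t)-e^{-2D}\le\beta(t)\le e^{L^{-5}}\beta(t')\le\bar\beta(t)+C_ML^{-5}.$$
Thus $-M/8-C\le a\le M/2+1$ on $[t_0,\zeta\wedge\zeta']$, which forces $\zeta'>\zeta$. Part (a) now follows from (\ref{det}) and (\ref{TV}).

\emph{Proof of (b).} By (\ref{det}), $\bar\beta\ge c\,z(0)$ on $[t_0,t_0+1/\kappa]$. So if $M$ is large and $a(\zeta)\ge M/2$, then $\zeta>t_0+1/\kappa$. For $t$ in the interval $\mathcal J=[\zeta-1/\kappa,\zeta-L^2]$, (\ref{det}) gives
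$$z(t)\le C\bar\beta(\zeta)\le Ce^{-M/2}\le C\beta(t),\qquad \bar\beta(t)\le Cz(t)\le Ce^{-M/2}.$$
So throughout $\mathcal J$, we have $a\ge M/2-C$ and $I_*\bar S^{\,\mathrm{blue}}(\phi_{\ell_-})\le C$.

Let $\mathcal N=\{\ell\psi(\xi)\le C_1D\}$. Since $\psi$ is Lipschitz, we can choose $C_1$ so that every particle outside $\mathcal N$ has $x_1<\ell_--1$ and $\phi_\ell\le2\phi_{\ell_-}$. Such a particle is blue. As $D^3=L^2\log^6L$, Lemma \ref{occ} gives $D\,\mathcal T(\one_{\mathcal N})=o_P(L^3/D)$.

The length of $\mathcal J$ is of order $L^3/D$. So whp some $t\in\mathcal J$ has $S_t(e^{x_1-L}\one_{\mathcal N})\le1/D$. At this time $\ell e^{-L}S_t(\phi_\ell)\le C$, and $e^{-L}Y(t)\le1/D+\hat Z(t)/(C_1D)$.
\end{proof}

\subsection{An approximate solution of the FKPP equation}

Let $\theta$ range over a fixed compact subset of $(0,\infty)$, on which $C_M$ may also depend. Put
$$\vartheta=\theta e^{M-s_0},\qquad \lambda_\theta=\lambda+\frac{\log\theta}T .$$
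Fix a small $\eps>0$. Regard $\sigma$ as a function of $(\xi_2,\dots,\xi_d)$. It is bounded, and it is smooth and positive on the projection of $F$.

Choose $\chi\in C_c^\infty(K)$ with $0\le\chi\le1$, whose support projects into the projection of $F$. We require $\chi=1$ near every point of $F$ at distance at least $\eps$ from $\partial F$. (When $d=1$, this means near the point $F$.) Let $u_\theta$ be given by Lemma \ref{facts}(e) for $b=\chi\sigma\log(\vartheta\sigma)$. With $\Phi_2$ as in (\ref{wave}), define on $\Omega_\ell$
$$w_\theta(x)=\alpha\vartheta e^y\big(\ell\psi(\xi)-u_\theta(\xi)\big)+\chi(\xi)\,\Phi_2\big(y+\log(\vartheta\sigma)\big).$$
This function vanishes on $\partial K$. Let $r_\theta=\cL w_\theta+\lambda_\theta w_\theta(1-w_\theta)$.

\begin{Lemma}\label{wlem}
If $\eps$ is small enough and $N$ is large, then $0\le w_\theta\le1-c_M$ and $w_\theta\le C_Me^{3y/4}$. Moreover
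\begin{gather}
|w_\theta-\theta\alpha e^{-s_0}\ell e^{-L}\phi_\ell|+|\theta\partial_\theta w_\theta-w_\theta|\le C_{M,\eps}e^y,\qquad |\nabla w_\theta|\le C_{M,\eps}\hat\phi,\label{w1}\\
|r_\theta|\le\eps'L^{-3}\hat\phi+C_{M,\eps}\big(L^{-3}e^y+L^{-1}e^{3y/2}\big)+C_Me^{3y/2}\one_{\{\chi(\xi)<1\}},\label{w2}
\end{gather}
where $\eps'$ does not depend on $N$ and tends to zero with $\eps$.
\end{Lemma}

\begin{proof}
The bounds (\ref{w1}) follow from the definition, because $\psi$, $u_\theta$ and $\theta\partial_\theta u_\theta$ are Lipschitz. In this proof, $O(\cdot)$ may depend on $M$ and $\eps$. Write $y'=y+\log(\vartheta\sigma)$.

We have $u_\theta=\chi\sigma\log(\vartheta\sigma)+O(\psi)$. On the support of $\chi$, Taylor's formula gives $\ell\psi(\xi)=\sigma|y|+O(y^2/L)$. By (\ref{wave}),
\begin{equation}\label{wform}
w_\theta=\chi\Big(\Phi(y')+O\big((1+y^2)e^y/L\big)\Big)+(1-\chi)\,\alpha\vartheta e^y\ell\psi(\xi)\big(1+O(1/L)\big).
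\end{equation}
The first bracket is positive for $|y|\le\sqrt L$, because $\Phi(y')\ge c_{M,\eps}(1+|y|)e^y$. For $|y|\ge\sqrt L$ it equals $\alpha\vartheta e^y(\ell\psi(\xi)+O(1))$. This is positive because $\ell\psi(\xi)\ge c_\eps|y|$ on the support of $\chi$. So $w_\theta\ge0$.

Since $\sigma$ is bounded, $y'\le C_M$. Hence $\Phi(y')\le1-c_M$ and $\Phi(y')\le C_Me^{3y/4}$. Where $\chi<1$ and $|y|\le\sqrt L$, the point $\xi$ is within $2\eps$ of $\partial F$, so $\ell\psi(\xi)\le C\eps^c|y|$ by Lemma \ref{facts}(c). The upper bounds on $w_\theta$ now follow from (\ref{wform}).

Let $g=\alpha\vartheta e^y(\ell\psi-u_\theta)$. By Lemma \ref{facts}(e),
$$(\cL+\lambda(\ell))g=-\alpha\vartheta e^y\ell^{-2}\psi(\xi)\cdot\frac12\int_F\chi\sigma^2\log(\vartheta\sigma).$$
By Lemma \ref{facts}(d) and the definition of $s_0$, the last factor tends to $2\Lambda(\log\vartheta+s_0)=2\Lambda(\log\theta+M)$ as $\eps\to0$. On the other hand,
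$$\lambda_\theta-\lambda(\ell)=2\Lambda(\log\theta+M)\ell^{-3}+O(L^{-4}).$$
The leading terms cancel, and $|(\cL+\lambda_\theta)g|\le\eps'L^{-3}\hat\phi+O(L^{-3}e^y)$.

Next, $\frac12\Phi_2''-\Phi_2'+\frac12\Phi_2=\frac12\Phi^2$. Each derivative falling on $\chi$ or $\sigma$ yields a factor $1/\ell$. So
$$(\cL+\lambda_\theta)\big(\chi\Phi_2(y')\big)=\tfrac12\chi\Phi(y')^2+O(e^{3y/2}/L).$$
Where $\chi=1$, (\ref{wform}) gives $\frac12\Phi(y')^2-\lambda_\theta w_\theta^2=O(e^{3y/2}/L)$. Elsewhere, both $\chi\Phi(y')^2$ and $w_\theta^2$ are at most $C_Me^{3y/2}$. This proves (\ref{w2}).
\end{proof}

\subsection{The product martingale}

We may stop the process as soon as one of the bounds in Lemma \ref{clock}(a) fails, since this changes $\zeta$ with vanishing probability. We also ignore the negligible event in $\cF_{t_0}$ on which $\zeta=t_0$.

For each family $j$, choose a constant $\theta_j(t_0)>0$, and let $\theta_j(t)$ solve
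\begin{equation}\label{ode}
\frac{\theta_j'}{\theta_j}=-\bar a'+\frac{\log\theta_j}T .
\end{equation}
Explicitly,
\begin{equation}\label{thetasol}
\log\theta_j(t)=e^{(t-t_0)/T}\log\theta_j(t_0)-O(t),\qquad O(t)=\int_{t_0}^te^{(t-s)/T}\,d\bar a(s).
\end{equation}
Up to time $\zeta$, these parameters stay in a compact set that depends only on $M$ and the initial values. If particle $i$ belongs to family $j$, write $w_i=w_{\theta_j(t)}(X^i(t))$, and define $r_i$ and $\partial_\theta w_i$ in the same way. Put
$$\Pi(t)=\prod_{i=1}^N(1-w_i)\in[0,1].$$

\begin{Lemma}\label{mart}
Fix $M$, and let $\eps=\eps_N\to0$ slowly enough. For any stopping times $\zeta_*\in[t_0,\zeta]$, we have $\E[\Pi(\zeta_*)\,|\,\cF_{t_0}]-\Pi(t_0)\to0$ in probability.
\end{Lemma}

\begin{proof}
First fix $\eps$. Let $\Xi=\Pi\sum_iw_i$, which lies in $[0,1]$. A jump onto particle $i$ multiplies $\Pi$ by $1-w_i$. So the mean change of $\Pi$ at a jump is $-\Xi_-/(N-1)=-\Xi_-\Delta A+O(N^{-2})$.

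Between jumps, use It\^o's formula and $\cL w_\theta=r_\theta-\lambda_\theta w_\theta(1-w_\theta)$. Write $dA=d(a-\bar a)+(\bar a'+\lambda)\,dt$. By (\ref{ode}), $\bar a'+\lambda-\lambda_\theta=-\theta'/\theta$. Therefore
\begin{equation}\label{dPi}
d\Pi=d\cM-\Xi_-\,d(a-\bar a)-\Pi\sum_i\bigg[\frac{r_i}{1-w_i}+\frac{\theta'}{\theta}\Big(\frac{\theta\partial_\theta w_i}{1-w_i}-w_i\Big)\bigg]dt+O(N^{-1})\,dA,
\end{equation}
where $\cM$ is a local martingale and $\theta$ is the parameter of particle $i$. We bound the other terms uniformly on $[t_0,\zeta]$. The last one is negligible because $A(\zeta)\le CL^3$.

\emph{The residual.} By (\ref{w2}), the bound on $\hat Z$ and Lemma \ref{occ},
$$\int_{t_0}^\zeta\sum_i\frac{|r_i|}{1-w_i}\,dt\le C_M\eps'+o_P(1)+C_M\mathcal T\big(e^{y/2}\one_{\{\chi<1\}}\big).$$
Whp, the last term has conditional mean at most $C_M\eps$.

\emph{The motion of $\theta$.} By Lemma \ref{wlem}, the factor multiplying $\theta'/\theta$ is at most $C_{M,\eps}e^y$ in absolute value. With $r=L^{3/4}$, we have $e^{x_1-L}\le\hat\phi/r+e^{x_1-L}\one_{\{\ell\psi\le r\}}$. By Lemma \ref{clock}(a), $|\theta'/\theta|\le C_ML^{-2}$ and $\int|\theta'/\theta|\le C_MD$. By Lemma \ref{occ}, the contribution of this term is at most
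$$C_{M,\eps}\Big(D/r+L^{-2}\,\mathcal T\big(\one_{\{\ell\psi\le r\}}\big)\Big)=o_P(1).$$

\emph{The roughness of the clock.} By Lemma \ref{wlem} and the bound on $\hat Z$, the drift of $\Xi$ between jumps is bounded, and so is the rate of its quadratic variation. The mean absolute value of a jump of $\Xi$ is $O(1/N)$. So on $[t_0,\zeta]$, $\Xi$ is the sum of a process with expected total variation $O(L^3)$ and a continuous martingale with quadratic variation $O(L^3)$. Since $|a-\bar a|\le2L^{-4}$, integration by parts gives $\sup|\int\Xi_-\,d(a-\bar a)|=O_P(1/L)$.

If $\eps_N\to0$ slowly enough, we thus have $\Pi=\Pi(t_0)+\cM+E$ on $[t_0,\zeta]$, with $\sup|E|\to0$ in probability. The jumps of $E$ are $O(1/N)$. Stop when $|E|$ exceeds $1$, which has vanishing probability. Then $\cM$ is a bounded martingale, and optional stopping gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
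Let $t$ be $t_0$ or $t_1$. By (\ref{norm}), (\ref{w1}) and the Lipschitz property of $\psi$, the sum of the $w_i$ over family $j$ is $\theta_j(t)q_j(t)+o_P(1)$. Also $\max_iw_i=o_P(1)$. Hence, on the event $\{\zeta\ge t\}$,
\begin{equation}\label{ends}
\Pi(t)=\exp\Big(-\sum_j\theta_j(t)q_j(t)\Big)+o_P(1).
\end{equation}

We first show that $\zeta<t_1$ is unlikely. Use a single family with $\theta(t_0)=M$, so that $\Pi(t_0)\to e^{-M}$. Suppose that $a(\zeta)\ge M/2$, and let $t$ be the time given by Lemma \ref{clock}(b). Integrate by parts in (\ref{thetasol}), and use $\bar a(t_0)\to0$ and the lower bound in Lemma \ref{clock}(a). For large $M$ this gives
$$O(t)\ge M/2-(e^\tau-1)M/8-C\ge M/3 .$$
So $\theta(t)\le M^2e^{-M/3}$. By (\ref{w1}) and Lemma \ref{clock}(b), $\sum_iw_i\le C\theta(t)+o(1)\le\frac12$ at time $t$. Thus $\Pi(t)\ge\frac12$.

Apply Lemma \ref{mart} at the minimum of $\zeta$ and the first time that $\Pi\ge\frac12$. It shows that this event has probability at most $2e^{-M}+o(1)$. Together with (\ref{stop1}), we obtain
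\begin{equation}\label{stop2}
\limsup_{N\to\infty}\P(\zeta<t_1)\le Ce^{-M/16}.
\end{equation}
With Lemma \ref{clock}(a), this shows that $\sup_{[t_0,t_1]}|a|$ is tight.

Now take $k$ families, with $\theta_j(t_0)=\theta_j^{\,e^{-\tau}}$. On $\{\zeta=t_1\}$, (\ref{thetasol}) gives $\theta_j(t_1)=\theta_je^{-O(t_1)}$. Replacing $\bar a$ by $a$ changes $O(t_1)$ by at most $CL^{-4}$. So $e^{-O(t_1)}$ is $1+o(1)$ times the variable $G$ for the interval $[t_0,t_1]$.

Apply Lemma \ref{mart} with $\zeta_*=\zeta$, and use (\ref{ends}), (\ref{stop2}) and $0\le\Pi\le1$. The upper limit of the $L^1$ norm of the difference in the proposition is then at most $Ce^{-M/16}$. Let $M\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{flux} and \ref{gen}}

Proposition \ref{main} says the following. Given $\cF_0$, the variables $Gq_j(\tau T)$ are asymptotically the increments of a stable subordinator of index $e^{-\tau}$, over consecutive intervals of lengths $q_j(0)$. These limit laws depend continuously on the point $(q_j(0))$ of the simplex and give no mass to the origin. So the approximation extends from Laplace transforms to bounded continuous functions of $\log G$ and $(q_j(\tau T))$.

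\begin{proof}[Proof of Theorem \ref{flux}]
Let $\cO_N(\tau)=-\int_0^{\tau T}e^{\tau-t/T}\,da(t)$, and let $0<s\le\frac1{16}$. Apply Proposition \ref{main} with one family, started at time $\tau T$. It shows that $\cO_N(\tau+s)-e^s\cO_N(\tau)$ is asymptotically independent of $\cF_{\tau T}$. Its limit law is that of $\log\mathcal S$, where $\mathcal S$ is positive stable of index $e^{-s}$. For imaginary $z$, we have $\E\mathcal S^z=\Gamma(1-ze^s)/\Gamma(1-z)$.

By Gauss's integral for the digamma function and an integration by parts,
$$\Psi(z):=\log\E e^{z\Upsilon(1)}=-z\,\frac{\Gamma'(1-z)}{\Gamma(1-z)} .$$
Hence $\int_0^s\Psi(ze^u)\,du=\log\E\mathcal S^z$. So the finite-dimensional distributions of $\cO_N$ converge to those of $\cO(\tau)=\int_0^\tau e^{\tau-u}\,d\Upsilon(u)$.

By Proposition \ref{main} and stationarity, the supremum of $|\cO_N|$ over a bounded interval is tight. After truncating $\cO_N$ at a fixed level, the mixed moments of its values and its integrals converge, by Fubini's theorem and dominated convergence. Removing the truncation, we find that
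$$-a(\tau T)=\cO_N(\tau)-\int_0^\tau\cO_N(u)\,du$$
converges, in finite-dimensional distributions, to $\cO(\tau)-\int_0^\tau\cO(u)\,du=\Upsilon(\tau)$. Finally, $A(\tau T)-J(\tau T)/N=O_P(L^3/N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
We use two standard facts \cite{bs,pitman,blg}. First, the normalized jumps on $[0,1]$ of a stable subordinator of index $e^{-s}$ have the Poisson--Dirichlet law $PD(e^{-s},0)$, and their locations are independent and uniform. Second, the transition of the Bolthausen--Sznitman coalescent over time $s$ merges the blocks according to the partition sampled from $PD(e^{-s},0)$.

Fix $0=s_0'<s_1'<\dots<s_m'$. By adding points, we may assume that the gaps are at most $\frac1{16}$. Fix an integer $k$. At each time $-s_j'T$ with $j\ge1$, give every particle an independent uniform label in $\{1,\dots,k\}$. The \emph{type} of a particle is the list of the labels given so far along its ancestral line.

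A \emph{weighted sample} consists of independent picks with probabilities proportional to $\phi_L(X^i)$. The largest weight of a particle tends to zero. So a new labeling divides the weight of each type into $k$ asymptotically equal parts.

Apply Proposition \ref{main} between the times $-s_j'T$ and $-s_{j-1}'T$, with the types as families. By the first fact, the types in a weighted sample at the later time have asymptotically the following conditional law. Sample a partition from $PD(e^{-(s_j'-s_{j-1}')},0)$. Give each block an independent uniform label, together with the earlier labels of an independent weighted pick at time $-s_j'T$.

Iterate this over $j=1,\dots,m$, and use the second fact. The labels of a weighted sample of size $n$ at time $0$ converge in law to the following array: run the Bolthausen--Sznitman coalescent, and give each block at each time $s_j'$ an independent uniform label. By Proposition \ref{good}, the same holds for a uniform sample.

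In both the particle system and the limit, the partition at time $s_j'$ equals the partition by the $j$th label, except with probability at most $n^2/k$. So the upper limit of the total variation distance between the two laws of the sequence of partitions is at most $2mn^2/k$. Let $k\to\infty$.

For the last assertion, take $s_m'=s$. Fix a finite partition of $\R^d$ into cells with boundaries of measure zero. At time $-sT$, add to the label of each particle the cell that contains $X^i/L$. The weight of a cell converges to the integral of $\psi^2$ over it, and the same argument applies.
\end{proof}

\end{document}
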